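\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}

\newcommand{\p}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\B}{\mathbb B}
\newcommand{\sO}{\mathscr O}
\newcommand{\sT}{\mathscr T}
\newcommand{\sN}{\mathscr N}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\vf}{\mathrm{vf}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{const}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Singular varieties with non-zero pluri-forms]{SINGULAR VARIETIES WITH NON-ZERO PLURI-FORMS AND THE RATIONAL QUOTIENT OF THE SMOOTH LOCUS}
\author{Claude}
\date{Autonomous unpublished manuscript}

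\begin{abstract}
Let $X$ be a projective klt variety of any dimension. We show that the rationally connected quotient of its smooth locus has a klt orbifold base with pseudo-effective canonical divisor, and that the reflexive pluri-forms on $X$ are exactly the orbifold tensors on a model of this base. Granted the recently announced non-vanishing theorem, which is not needed in low dimension, $X$ therefore carries a non-zero pluri-form if and only if its smooth locus is not rationally connected. We also prove Campana's conjecture that slope rationally connected orbifolds are connected by orbifold rational curves, for finite integral multiplicities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A variety $V$, proper or not, is called rationally connected when two general points lie in the image of a morphism $\p^1\to V$. A \emph{pluri-form} on a normal projective variety $X$ is a global section of $(\Omega^1_X)^{[\otimes m]}$, the reflexive hull of $(\Omega_X^1)^{\otimes m}$, for some $m>0$. Pluri-forms vanish on a rationally connected $X$ which is smooth \cite[Cor. IV.3.8]{Kol96}, or factorial with canonical singularities \cite[Thm. 3.3]{GKP14}. Factoriality cannot be dropped \cite[Example 3.7]{GKP14}.

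Ou classified the rationally connected canonical surfaces with non-zero pluri-forms \cite{Ou13}. Such a surface is fibred over $\p^1$, its pluri-forms are computed by the multiple fibres, and they come from a curve of positive genus after a cover which is \'etale in codimension $1$. In \cite{Ou14} he obtained the fibration and the formula for $\Q$-factorial terminal threefolds, and necessary conditions for canonical threefolds. Our purpose is to treat all dimensions and all varieties of \emph{klt type}, that is, all $X$ such that $(X,D)$ is klt for some effective $\Q$-divisor $D$.

The following Seifert construction (compare \cite{Kol04,LT26}) shows what to expect.

\begin{const}\label{const}
Let $(G,\Delta)$ be a projective klt pair with $\Delta=\sum(1-1/r_i)D_i$, where the $r_i$ are positive integers and the $D_i$ are reduced $\Q$-Cartier divisors without common components. Choose a Cartier divisor $H$ and put
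\[
M=H+\sum_i\frac1{r_i}D_i,\qquad X_M=\operatorname{Proj}_G\bigoplus_{a,b\geqslant0}\sO_G(\lfloor aM\rfloor)\,u^av^b,
\]
with grading $a+b$. Then $X_M$ is klt, and $\kappa:X_M\to G$ is a $\p^1$-fibration with fibres of multiplicity $r_i$ along $D_i$ (see Lemma \ref{seifert}).
\end{const}

\begin{exmp}\label{septic}
Take $G=\p^2$ and $\Delta=M=\frac12C$, with $C$ a smooth septic; a similar example with a sextic is in \cite[\S2.3]{Ou14}. The threefold $X=X_M$ is rational and has only transversal $A_1$ singularities. By \eqref{order} below, the sections of $2(K_{\p^2}+\Delta)\sim\sO(1)$ pull back to pluri-forms. Since $X_{\reg}$ contains $\p^1\times(\p^2\setminus C)$, its fundamental group is a quotient of $\pi_1(\p^2\setminus C)=\mathbb Z/7$. The double fibres kill the square of the meridian, so $X_{\reg}$ is simply connected. Thus the description by covers in \cite[Thm. 1.5]{Ou13} already fails for canonical threefolds.
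\end{exmp}

The description by multiple fibres does generalise. By a \emph{fibration} we mean a dominant rational map $f:X\dashrightarrow Z$ of normal projective varieties with $\C(Z)$ algebraically closed in $\C(X)$. Let $U_f$ be the open subset of $X_{\reg}$ where $f$ is defined. If $F$ is a prime divisor on $X$, the restriction of $\ord_F$ to $\C(Z)$ is either trivial or equal to $r_F\ord_P$, for an integer $r_F\geqslant1$ and a prime divisor $P$ on some birational model of $Z$. In the second case we say that $F$ \emph{lies over} $P$. Following Campana \cite{Cam04}, we define
\[
r(P)=\inf\{r_F\mid F\subset X\text{ lies over }P\}\in\mathbb N\cup\{\infty\},\qquad
\Delta_Z=\sum_{P\subset Z}\Bigl(1-\frac1{r(P)}\Bigr)P .
\]
Only divisors on $X$ itself are counted in $r(P)$.

\begin{thm}\label{main}
Let $X$ be a projective variety of klt type. There is a fibration $\rho:X\dashrightarrow Z$ with the following properties.
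\begin{enumerate}
\item The general fibre of $U_\rho\to Z$ is rationally connected, and $\rho$ contracts every free rational curve in $U_\rho$. This determines $\rho$ up to birational equivalence of $Z$.
\item $Z$ is $\Q$-factorial, $(Z,\Delta_Z)$ is klt, and $K_Z+\Delta_Z$ is pseudo-effective.
\item If $\ell>0$ and $\ell(K_Z+\Delta_Z)$ is Cartier, then pull-back embeds $H^0(Z,\ell(K_Z+\Delta_Z))$ in $H^0(X,(\Omega^1_X)^{[\otimes \ell\dim Z]})$.
\item If $X$ is $\Q$-factorial, then $\rho$ is almost holomorphic, and it is a morphism when $\dim Z=1$.
\end{enumerate}
\end{thm}

To compute all pluri-forms, we need every $P$ with $r(P)<\infty$. Choose a resolution of $Z$ on which all these $P$ are divisors and on which the divisors with $r(P)\ne1$ have simple normal crossings. Remove those with $r(P)=\infty$. Call the result $Z^\circ$, and put $\Delta^\circ=\sum_{P\subset Z^\circ}(1-1/r(P))P$. In local coordinates with $\Delta^\circ=\sum(1-1/r_i)\{z_i=0\}$, the sheaf $\sT^m(Z^\circ,\Delta^\circ)$ of \emph{orbifold tensors} is freely generated by the tensors
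\[
\prod_i z_i^{-\lfloor j_i(I)(1-1/r_i)\rfloor}\,dz_I,\qquad dz_I=dz_{i_1}\otimes\dots\otimes dz_{i_m},
\]
where $j_i(I)$ is the number of occurrences of $i$ in $I=(i_1,\dots,i_m)$.

\begin{thm}\label{forms}
In the situation of Theorem \ref{main}, pull-back gives isomorphisms
\[
H^0(X,(\Omega^1_X)^{[\otimes m]})\cong H^0(Z^\circ,\sT^m(Z^\circ,\Delta^\circ))\qquad(m>0).
\]
If $Z$ is a curve, the right-hand side is $H^0(Z,\sO_Z(mK_Z+\lfloor m\Delta_Z\rfloor))$.
\end{thm}

The case $Z=\p^1$ gives the formulas of \cite{Ou13,Ou14}. To decide when these spaces vanish, we refer to the non-vanishing statement
\begin{itemize}
\item[(NV)] every smooth projective variety with pseudo-effective canonical divisor has a non-zero pluricanonical form.
\end{itemize}
A proof of (NV) in all dimensions is announced in the preprint \cite{OAI26}. We keep its use explicit.

\begin{thm}\label{criterion}
For a projective variety $X$ of klt type, the following are equivalent:
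\begin{enumerate}
\item[(a)] $X_{\reg}$ is rationally connected;
\item[(b)] the variety $Z$ of Theorem \ref{main} is a point;
\item[(c)] for each ample line bundle $A$, we have $H^0(X,(\Omega^1_X)^{[\otimes m]}\otimes A)=\{0\}$ for $m\gg0$.
\end{enumerate}
They imply
\begin{enumerate}
\item[(d)] $X$ has no non-zero pluri-form.
\end{enumerate}
Granted {\rm(NV)}, all four conditions are equivalent. This holds without {\rm(NV)} if $\dim X\leqslant3$, if $X$ is rationally connected and $\dim X\leqslant4$, or if $X$ is rationally connected and canonical and $\dim X\leqslant5$.
\end{thm}

For smooth $X$, the implication (d)$\Rightarrow$(a) is Mumford's conjecture. Its analogue for orbifolds was proposed by Campana \cite{Cam16}. Let $Y$ be smooth and projective, and let $D=\sum(1-1/r_i)D_i$ have simple normal crossing support, with positive integers $r_i$. The pair $(Y,D)$ is \emph{slope rationally connected} if, for each ample $A$, we have $H^0(Y,\sT^m(Y,D)\otimes A)=\{0\}$ for $m\gg0$. Equivalent definitions are given in \cite[Thm. 1.1]{Cam16}.

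\begin{thm}\label{campana}
If $(Y,D)$ is slope rationally connected, then two general points of $Y$ are joined by a curve $g:\p^1\to Y$ such that $g^*D_i$ is divisible by $r_i$ for every $i$.
\end{thm}

The closest earlier results on rational curves concern Fano varieties. Keel and McKernan proved that a log del Pezzo surface has rationally connected smooth locus \cite{KM99}. Building on work of Chen and Tseng \cite{CT26a}, Xu recently proved this for klt Fano varieties of any dimension \cite{Xu26}. We use his result, stated as Theorem \ref{xu}, in an essential way. Orbifold rational connectedness of weak Fano orbifolds is proved in \cite{CT26b}, after a reduction in \cite{LT26}. For log smooth pairs, a quotient with pseudo-effective orbifold base was constructed in \cite{Cam16}, but its fibres are described by slopes rather than by rational curves.

To pass from Fano varieties to arbitrary ones, we need a version of the theorem of Graber, Harris and Starr \cite{GHS03} for non-proper fibres. We obtain it by analytic gluing. Correcting a non-holomorphic map by inserting rational curves is an idea used by Gournay \cite{Gou12}. Approximation theorems for projective rationally connected fibrations are due to Du, Guo and Xie \cite{DGX26}; see also \cite{VF26} for related work on open varieties. We prove the statement we need in full and claim no priority for the principle behind it.

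\section{Notation and outline of paper}

The ground field is $\C$ and varieties are irreducible. We follow \cite{KM98} for the minimal model program (MMP). The log discrepancy of a divisor $P$ over a pair $(Z,\Delta)$ is written $a(P;Z,\Delta)$. A point counts as rationally connected, and its canonical divisor as pseudo-effective.

Let $U$ be a smooth quasi-projective variety. A morphism $g:\p^1\to U$ is \emph{free} if $g^*T_U$ is nef, and \emph{very free} if $g^*T_U$ is ample. We use the following facts from \cite[II.3 and IV.3]{Kol96}. A general deformation of a free curve passes through a general point and avoids any given closed subset of codimension at least $2$. The deformations of a very free curve join two general points, and $U$ is rationally connected if and only if it contains a very free curve. So removing a closed subset of codimension at least $2$ does not affect rational connectedness.

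Let $f:X\dashrightarrow Z$ be a fibration. Over a dense open subset of $Z$, the morphism $U_f\to Z$ is smooth and surjective with irreducible fibres. Hence $r(P)=1$ for almost all prime divisors on $Z$, and only finitely many $P$ with $r(P)<\infty$ are exceptional over $Z$. We make two definitions.
\begin{itemize}
\item $f$ is \emph{good} if the general fibre of $U_f\to Z$ is rationally connected.
\item The base $Z$ is \emph{admissible} if it is $\Q$-factorial and $(Z,\Delta_Z)$ is klt. In particular $r(P)<\infty$ for every prime divisor $P\subset Z$.
\end{itemize}
Goodness can be tested on any open subset of $U_f$ whose complement in $X$ has codimension at least $2$. It is therefore independent of the birational model of $Z$.

Suppose that $F$ lies over $P$, and let $r=r_F$ and $k=\dim Z$. Pass to a model on which $P$ is a divisor. The map $F\dashrightarrow P$ is generically smooth. So at each point of a dense Zariski open subset of $F$ there are analytic coordinates, with $F=\{x_1=0\}$ and $P=\{z_1=0\}$, in which $f$ is given by
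\begin{equation}\label{normal}
(z_1,\dots,z_k)=(x_1^r,x_2,\dots,x_k).
\end{equation}
For a rational tensor $\theta=\sum h_I\,dz_I$ on $Z$, this gives
\begin{equation}\label{order}
\ord_F(f^*\theta)=\min_I\bigl(r\ord_P(h_I)+(r-1)j_1(I)\bigr).
\end{equation}

We will obtain $\rho$ as a good fibration with admissible base of least dimension. In \S3 we construct rational curves in non-proper fibrations over $\p^1$. In \S4 we use them to show that goodness and admissibility survive composition with a Mori fibration of $(Z,\Delta_Z)$. The theorems of the introduction are proved in \S5, \S6 and \S7.

\section{Non-proper fibrations over the projective line}

In this section $p:W\to\p^1$ is a smooth morphism of relative dimension $n\geqslant1$ from a quasi-projective variety. Let $W^{\vf}$ be the union of the very free curves of the fibres of $p$. If $g$ is such a curve, then $H^1(\p^1,g^*T_{W/\p^1}(-2))=0$. Hence evaluation at $0$ and $\infty$, from the relative Hom scheme to $W\times_{\p^1}W$, is smooth at $g$. In particular $W^{\vf}$ is Zariski open.

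\subsection{From continuous sections to algebraic sections}

\begin{thm}\label{gluing}
Let $S\subset\p^1$ be a non-empty finite set. Let $\sigma$ be a continuous section of $p$ which is holomorphic near $S$ and maps $\p^1\setminus S$ into $W^{\vf}$. Then $p$ has an algebraic section which agrees with $\sigma$ on $S$.
\end{thm}

The idea is to join two holomorphic sections over an annulus by a family of rational curves, and to evaluate these curves at a high power of the coordinate of the annulus. This substitution is familiar from the construction of Poletsky discs.

\begin{proof}
Choose the coordinate $z$ on $\p^1$ so that $\infty\in S$. Let $\B\subset\C^n$ be the open unit ball.

\emph{Step 1: local families of connecting curves.} Let $x\in W^{\vf}$. Composing a very free curve through $x$ with a double cover of $\p^1$, we obtain a very free curve $g$ of the fibre with $g(0)=g(\infty)=x$. The evaluation map then has a local holomorphic section near $(x,x)$. So $x$ has a Euclidean neighbourhood $O$ with a holomorphic map
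\[
\Phi:(O\times_{\p^1}O)\times\p^1\to W,\qquad p(\Phi(a,b,w))=p(a),\quad\Phi(a,b,0)=a,\quad\Phi(a,b,\infty)=b .
\]
We may take $O$ isomorphic to $p(O)\times\B$ over $p(O)$.

\emph{Step 2: a holomorphic section outside finitely many squares.} By \cite[Lemme 1.5]{Jou73}, there is a torsor $\widetilde W\to W$ under a vector bundle such that $\widetilde W$ is a closed subvariety of some $\C^d$. A partition of unity lifts $\sigma$ to a continuous map $\tau:\p^1\to\widetilde W$ which is holomorphic on an open set $V$ with $S\subset V\neq\p^1$. As $\widetilde W$ is affine, $T_{\widetilde W/\p^1}$ has a complement in the trivial bundle $\widetilde W\times\C^d$. On a neighbourhood of the zero section of this complement, $(x,v)\mapsto(p(x),x+v)$ is a biholomorphism onto an open set $\mathcal U\subset\p^1\times\C^d$. Inverting it and projecting to $W$ gives a holomorphic submersion $\lambda:\mathcal U\to W$ over $\p^1$ with $\lambda(z,\tau(z))=\sigma(z)$.

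Take a square grid in $\C$, and let $Q_1,\dots,Q_s$ be its closed squares which are not contained in $V$. If the grid is fine enough, each $Q_j$ misses $S$ and $\sigma(Q_j)$ lies in a neighbourhood $O_j$ as in Step 1. Denote the corresponding maps by $\Phi_j$ and $e_j:p(O_j)\times\B\xrightarrow{\sim}O_j$.

The compact set $\Sigma=\p^1\setminus\bigcup_j\operatorname{int}Q_j$ has interior contained in $V$, and its complement has finitely many components. By Mergelyan's theorem, $\tau|_\Sigma$ is a uniform limit of rational maps $\tau_0$ to $\C^d$ without poles on $\Sigma$. After a small correction we may assume that $\tau_0=\tau$ on $S$. For a close approximation, $\sigma_0(z)=\lambda(z,\tau_0(z))$ is a holomorphic section over a neighbourhood $\Omega\ne\p^1$ of $\Sigma$, and $\sigma_0(\partial Q_j)\subset O_j$ for all $j$.

On the open Riemann surface $\Omega$, the bundle $\sigma_0^*T_{W/\p^1}$ is trivial, and the surjection onto it given by the vertical derivative of $\lambda$ splits. Let $\Lambda(z):\C^n\to\C^d$ be a holomorphic splitting and put $e(z,y)=\lambda(z,\tau_0(z)+\Lambda(z)y)$. After shrinking $\Omega$ around $\Sigma$ and rescaling $\Lambda$, we have an open embedding over $\Omega$
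\[
e:\Omega\times\B\to W,\qquad e(z,0)=\sigma_0(z),\qquad e\bigl((\Omega\cap Q_j)\times\B\bigr)\subset O_j .
\]

\emph{Step 3: inserting the curves.} Choose a number $t>1$ close to $1$ and conformal isomorphisms $w_j:\operatorname{int}Q_j\to\{|w|<t^3\}$ such that $\{|w_j|\geqslant t^{-2}\}\subset\Omega$. This is achieved by rescaling fixed Riemann maps. Cover $\p^1$ by
\[
\Omega_0=\p^1\setminus\bigcup_j\{|w_j|\leqslant t\},\qquad R_j=\{t^{-2}<|w_j|<t^2\},\qquad \Omega_j=\{|w_j|<t^{-1}\}.
\]
The only overlaps are the annuli $R_j^+=R_j\cap\Omega_0$ and $R_j^-=R_j\cap\Omega_j$. For $z\in\overline{R_j}$, $|x|,|y|\leqslant\frac12$ and a positive integer $N$, set
\[
\Psi_{j,N}(z,x,y)=\Phi_j\bigl(e_j(z,x),\,e(z,y),\,w_j(z)^N\bigr).
\]
As $N\to\infty$, this tends uniformly to $e(z,y)$ for $z\in R_j^+$, and to $e_j(z,x)$ for $z\in R_j^-$. For large $N$ we can thus write
\[
\Psi_{j,N}=e(z,y+G_{j,N}(z,x,y))\ \text{ on }R_j^+,\qquad
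\Psi_{j,N}=e_j(z,x+H_{j,N}(z,x,y))\ \text{ on }R_j^-,
\]
where $G_{j,N}$ and $H_{j,N}$ are holomorphic and tend uniformly to $0$. By Cauchy's estimates, so do their derivatives in $(x,y)$ for $|x|,|y|\leqslant\frac14$.

\emph{Step 4: removing the error.} Let $\mathcal B$ be the Banach space of tuples $(c_j,d_j)_j$ of bounded holomorphic maps $c_j:R_j^+\to\C^n$ and $d_j:R_j^-\to\C^n$. We attach to each tuple bounded holomorphic maps $\alpha$ on $\Omega_0$, $\beta_j$ on $\Omega_j$, and $\alpha_j',\beta_j'$ on $R_j$, such that
\[
\alpha-\alpha_j'=c_j\ \text{ on }R_j^+,\qquad\beta_j-\beta_j'=d_j\ \text{ on }R_j^-,\qquad\alpha|_S=0 .
\]
Cauchy's formula writes a bounded holomorphic function on one of these annuli as the sum of two bounded functions. One extends over the inner side. The other extends over the outer side and vanishes at $\infty$. Let $\beta_j$ be the inner part of $d_j$. Let $\alpha$ be the sum of the outer parts of all the $c_j$, minus a rational map with the same values on $S$ whose only pole is at $w_1=0$. We choose this rational map linearly in those values. Then $\alpha'_j=\alpha-c_j$ and $\beta'_j=\beta_j-d_j$ extend to $R_j$. All these operators are linear and bounded for the supremum norms, by a constant $C$ independent of $N$.

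For large $N$, the map
\[
(c_j,d_j)_j\longmapsto\bigl(G_{j,N}(z,\beta'_j,\alpha'_j),\ H_{j,N}(z,\beta'_j,\alpha'_j)\bigr)_j
\]
is a contraction of the closed ball of radius $1/(4C)$ in $\mathcal B$. At its fixed point, the sections
\[
e(z,\alpha(z))\ \text{ on }\Omega_0,\qquad\Psi_{j,N}(z,\beta_j'(z),\alpha_j'(z))\ \text{ on }R_j,\qquad e_j(z,\beta_j(z))\ \text{ on }\Omega_j
\]
agree on the overlaps. They define a holomorphic section of $p$ which equals $\sigma$ on $S$. It is algebraic by Chow's theorem.
\end{proof}

\subsection{Rational multisections}

A continuous section need not exist when the fibres are not simply connected. A cyclic base change removes this obstruction.

\begin{prop}\label{multisection}
Assume that $p$ is surjective and that its general fibre is irreducible and rationally connected. Then any two points of $W$ in distinct fibres lie on a rational curve in $W$.
\end{prop}

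\begin{proof}
Choose a finite set $S\subset\p^1$, containing the images of the two points, outside which $W^{\vf}\to\p^1$ is a topological fibre bundle \cite[Cor. 5.1]{Ver76}. Its fibre $J$ is a smooth connected variety which contains a very free curve $g$. The group $\pi_1(J)$ is finite, by a standard argument. On the irreducible family of very free deformations of $g$ fixing $g(0)$, evaluation at $\infty$ is dominant, so its image in $\pi_1(J)$ has finite index \cite[Prop. 2.10]{Kol95}. But it is homotopic to evaluation at $0$, which is constant.

Since $p$ is smooth and surjective, it has a holomorphic section over a small closed disc around each point of $S$. We make two of these sections pass through the given points. We choose them not contained in $W\setminus W^{\vf}$ and shrink the discs, so that the punctured discs map into $W^{\vf}$.

Choose a coordinate $z$ in which all the discs lie in $\{|z|<1\}$. Removing their interiors from $\{|z|\leqslant1\}$ leaves a surface which deformation retracts onto the union of their boundary circles and some connecting arcs. Our sections extend over the arcs because $J$ is connected. By homotopy lifting, they extend to a continuous section $\sigma$ over $\{|z|\leqslant1\}$, with values in $W^{\vf}$ outside $S$.

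Trivialise the bundle over the disc $\{|z|\geqslant1\}$. Then $\sigma$ restricted to the unit circle is a loop in $J$. Let $\nu$ be its order in $\pi_1(J)$. After the base change $z\mapsto z^\nu$ the loop is contractible, so the pull-back of $\sigma$ extends over $\p^1$, with values in the very free locus outside the preimage of $S$. Apply Theorem \ref{gluing} to the pulled-back family and project the resulting section to $W$.
\end{proof}

\section{Mori fibrations of the orbifold base}

\subsection{Rational curves on the fibres}

\begin{thm}[{\cite[Thm. 1.1 and Cor. 1.2]{Xu26}}]\label{xu}
The smooth locus of a complex projective klt Fano variety is rationally connected.
\end{thm}

We need an orbifold form of this result. Deducing it through a Seifert construction is an idea of Lehmann and Tanimoto \cite{LT26}.

\begin{lemma}\label{seifert}
In Construction \ref{const}, the variety $X_M$ is klt, the morphism $\kappa$ is equidimensional with general fibre $\p^1$, and $\kappa^*D_i$ is $r_i$ times a reduced divisor. All other prime divisors of $G$ have multiplicity $1$. There are disjoint $\Q$-Cartier prime divisors $S_0$, $S_\infty$ such that $(X_M,S_0+S_\infty)$ is lc and
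\[
S_\infty\sim_\Q S_0+\kappa^*M,\qquad K_{X_M}+S_0+S_\infty\sim_\Q\kappa^*(K_G+\Delta).
\]
\end{lemma}

\begin{proof}
Work over an open set where $\ell M$ is principal, and let $G'=\operatorname{Spec}\bigoplus_{a=0}^{\ell-1}\sO(\lfloor aM\rfloor)$ be the associated cyclic cover. It is normal, and in codimension $1$ it ramifies exactly over the $D_i$, with indices $r_i$. So $K_{G'}$ is the pull-back of $K_G+\Delta$, and $G'$ is klt by \cite[Prop. 5.20]{KM98}. Taking invariants in $\sO_{G'}[u,v]$ identifies $X_M$ with $(G'\times\p^1)/\mu_\ell$, where $\mu_\ell$ acts faithfully on $\p^1$ by rotations. This diagonal action is free in codimension $1$. Let $S_0$ and $S_\infty$ be the images of $\{u=0\}$ and $\{v=0\}$. The local assertions now follow from those for $G'\times\p^1$. The same charts show that, for a rational top form $\omega$ with divisor $K_G$,
\[
\dv(u/v)=S_0-S_\infty+\kappa^*M,\qquad \dv\bigl(\kappa^*\omega\wedge d\log(u/v)\bigr)=\kappa^*(K_G+\Delta)-S_0-S_\infty.\qedhere
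\]
\end{proof}

\begin{lemma}\label{orbicurves}
Let $(G,\Delta)$ be as in Construction \ref{const}, with $\dim G>0$. Assume that $-(K_G+\Delta)$ is ample and that each $D_i$ is $\Q$-linearly equivalent to a multiple of it. Let $\Xi\subset G$ be closed of codimension at least $2$. Then two general points of $G$ are joined by a curve $g:\p^1\to G_{\reg}\setminus\Xi$ such that each $g^*D_i$ is divisible by $r_i$.
\end{lemma}

\begin{proof}
Take for $H$ a positive Cartier multiple of $-(K_G+\Delta)$. Then $M\sim_\Q-c(K_G+\Delta)$ with $c>0$. The divisor $S_\infty\sim_\Q S_0+\kappa^*M$ is semiample. It defines a birational morphism $X_M\to\overline X$ which contracts $S_0$ to a point and is an isomorphism elsewhere. Lemma \ref{seifert} gives
\[
K_{X_M}+(1-1/c)S_0\sim_\Q-(1+1/c)S_\infty .
\]
Hence $\overline X$ is a klt Fano variety. By Theorem \ref{xu}, two general points of $\overline X$ are joined by a very free curve in $\overline X_{\reg}$. We may choose it to avoid the image of $S_0$ and the set $\kappa^{-1}(\Xi\cup G_{\mathrm{sing}})$, both of codimension at least $2$. Let $g$ be its composition with $\kappa$. The divisibility holds because $\frac1{r_i}\kappa^*D_i$ is Cartier on the smooth locus of $X_M$.
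\end{proof}

\subsection{Lowering the dimension of the base}

In the next two propositions, $f:X\dashrightarrow Z$ is a good fibration with admissible base, and $q:Z\to T$ is a $(K_Z+\Delta_Z)$-Mori fibration. Multiplicities on $T$ refer to $q\circ f$.

\begin{prop}\label{good}
The fibration $q\circ f$ is good.
\end{prop}

\begin{proof}
Let $U=U_f$. Choose a dense open set $V\subset Z_{\reg}$ over which $U\to Z$ is smooth and surjective, with irreducible rationally connected fibres. For each prime divisor $P\subset Z\setminus V$, choose $F$ over $P$ with $r_F=r(P)$. There is a closed set $\Xi\supset Z_{\mathrm{sing}}$ of codimension at least $2$ with the following property. Every point of $Z\setminus(V\cup\Xi)$ lies on a single such $P$, and is the image of a point of $F$ where \eqref{normal} holds. Taking an $r(P)$-th root of the first coordinate, we obtain:
\begin{itemize}
\item[$(*)$] a holomorphic germ $\gamma:(\C,0)\to Z\setminus\Xi$ which meets $V$ lifts to $U$, provided that $r(P)$ divides $\ord_0\gamma^*P$ for every $P$.
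\end{itemize}

Let $G$ be a general fibre of $q$, and let $U_G$ be its preimage in $U$. The variety $U_G$ is smooth and irreducible, and it dominates $G$. Since $q$ has relative Picard number $1$, the pair $(G,\Delta_Z|_G)$ and the set $\Xi\cap G$ satisfy the hypotheses of Lemma \ref{orbicurves}. So for general $u_1,u_2\in U_G$ there is a curve $g:\p^1\to G\setminus\Xi$ through $f(u_1)$ and $f(u_2)$ such that $g^*P$ is divisible by $r(P)$ for all $P$.

Let $W'$ be the closure in $U\times_Z\p^1$ of the smooth variety $U\times_Zg^{-1}(V)$. Let $W''\to W'$ be a projective resolution which is an isomorphism over the smooth locus, and let $W\subset W''$ be the open set where $W''\to\p^1$ is smooth. By $(*)$, the map $W'\to\p^1$ has a holomorphic section near every point of $\p^1$. These sections lift to $W''$ by properness. The lifts lie in $W$, since a map of manifolds is submersive along a section. Hence $W\to\p^1$ is surjective.

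Its general fibre is a fibre of $U\to Z$ over $V$. If this fibre is a point, then $W\cong\p^1$. Otherwise Proposition \ref{multisection} applies. In both cases we get a rational curve in $W$ whose image in $U_G$ contains $u_1$ and $u_2$. Thus $U_G$ is rationally connected.
\end{proof}

\begin{prop}\label{admissible}
The base $T$ is admissible.
\end{prop}

\begin{proof}
The variety $T$ is $\Q$-factorial by \cite[Cor. 3.18]{KM98}. Choose a general effective ample $\Q$-divisor $\Theta$ such that $(Z,\Delta_Z+\Theta)$ is klt and $K_Z+\Delta_Z+\Theta\sim_\Q q^*N$ for a $\Q$-divisor $N$. For a prime divisor $Q\subset T$, let $t_Q$ be the log canonical threshold of $q^*Q$ for this pair over the generic point of $Q$. The discriminant is $B_T=\sum(1-t_Q)Q$.

Let $P\subset Z$ be a prime divisor dominating $Q$, with coefficient $e$ in $q^*Q$. A divisor over $P$ of index $r(P)$ lies over $Q$ with index $e\,r(P)$. Hence $r(Q)\leqslant e\,r(P)$. We also have $t_Q\leqslant1/(e\,r(P))$. Therefore $\Delta_T\leqslant B_T$.

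We apply the canonical bundle formula of Kawamata and Ambro \cite[Thm. 0.2]{Amb04}. On a sufficiently high log resolution $\mu:T'\to T$ of $(T,\Delta_T)$, it gives $\mu^*N=K_{T'}+B_{T'}+M_{T'}$. Here $M_{T'}$ is nef, the coefficients of $B_{T'}$ are less than $1$, and $\mu_*B_{T'}=B_T$. The negativity lemma gives $\mu^*\mu_*M_{T'}\geqslant M_{T'}$. Thus
\[
\mu^*(K_T+\Delta_T)\leqslant\mu^*(K_T+B_T)\leqslant K_{T'}+B_{T'},
\]
and $(T,\Delta_T)$ is klt.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Construction of the fibration}

A section of $\ell(K_Z+\Delta_Z)$ may acquire poles along divisors of $X$ whose image in $Z$ has codimension at least $2$. The next lemma chooses a model for which this does not happen.

\begin{lemma}\label{extract}
Let $f:X\dashrightarrow Z$ have admissible base. After replacing $Z$ by another admissible birational model, we have
\begin{equation}\label{discrep}
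a(P;Z,\Delta_Z)\geqslant 1/r(P)\quad\text{for every divisor $P$ over $Z$.}
\end{equation}
\end{lemma}

\begin{proof}
A divisor violating \eqref{discrep} is exceptional over $Z$, has finite multiplicity, and has log discrepancy less than $1$. There are finitely many such divisors. By \cite[Cor. 1.4.3]{BCHM10}, there is a projective birational morphism $\mu:Z'\to Z$, with $Z'$ $\Q$-factorial, which extracts exactly them. For each of them $1-1/r(P)<1-a(P;Z,\Delta_Z)$, so $K_{Z'}+\Delta_{Z'}\leqslant\mu^*(K_Z+\Delta_Z)$. Thus no log discrepancy decreases, and $(Z',\Delta_{Z'})$ is klt. The extracted divisors now satisfy \eqref{discrep} with equality.
\end{proof}

Let $X$ be of klt type. The inverse of a small $\Q$-factorialisation of $X$ is a good fibration with admissible base. Among all good fibrations with admissible base, choose $\rho:X\dashrightarrow Z$ with $k=\dim Z$ minimal. By Lemma \ref{extract} we may assume \eqref{discrep}.

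Suppose that $K_Z+\Delta_Z$ is not pseudo-effective. By \cite[Cor. 1.3.3]{BCHM10}, some $(K_Z+\Delta_Z)$-MMP $Z\dashrightarrow Z'$ ends with a Mori fibration $Z'\to T$. The MMP extracts no divisor, so the transform of $\Delta_Z$ is $\Delta_{Z'}$, and $Z'$ is admissible. By Propositions \ref{good} and \ref{admissible}, $X\dashrightarrow T$ is a good fibration with admissible base. This contradicts the minimality of $k$. We have proved (2) and the first assertion of (1).

\subsection{Positivity on the initial variety}

The remaining assertions are clear if $k=0$, so let $k>0$. Fix a non-zero rational $k$-form $\omega$ on $Z$, and put
\[
K_Z=\dv\omega,\qquad L=\sum_{F\subset X}\ord_F(\rho^*\omega)\,F .
\]
No component of $L$ dominates $Z$. For a $\Q$-divisor $H$ on $Z$, let $\rho^*H$ be the closure in $X$ of its pull-back to $U_\rho$. If $F$ lies over $P$, then \eqref{order} and \eqref{discrep} give
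\[
\ord_F(\rho^*\omega)=r_F(\ord_P\omega+1)-1=r_F\bigl(\ord_P(K_Z+\Delta_Z)+a(P;Z,\Delta_Z)\bigr)-1\geqslant r_F\ord_P(K_Z+\Delta_Z).
\]
Thus $L\geqslant\rho^*(K_Z+\Delta_Z)$. If $H$ and $\ell(K_Z+\Delta_Z)$ are Cartier, the map $h\mapsto\rho^*(h\,\omega^{\otimes\ell})$ therefore factors as
\begin{equation}\label{inject}
H^0(Z,\ell(K_Z+\Delta_Z)+H)\hookrightarrow H^0(X,\ell L+\rho^*H)\hookrightarrow H^0\bigl(U_\rho,(\Omega^1_{U_\rho})^{\otimes k\ell}(\rho^*H)\bigr).
\end{equation}
Taking $H=0$ proves (3). Since $K_Z+\Delta_Z$ is pseudo-effective, \cite[Cor. V.1.4]{Nak04}, applied on a resolution, gives an effective ample Cartier divisor $H$ such that
\begin{equation}\label{twisted}
H^0(Z,\ell(K_Z+\Delta_Z)+H)\neq\{0\}\quad\text{for all sufficiently divisible }\ell>0 .
\end{equation}

\begin{proof}[End of the proof of (1)]
Let $g$ be a free curve in $U_\rho$. It has non-negative degree on effective divisors, so $\deg g^*L\geqslant0$ by \eqref{inject} and \eqref{twisted}. Let $\sN\subset\Omega^1_{U_\rho}$ be the saturation of the image of $\rho^*\Omega^1_Z$. Outside a subset of codimension at least $2$, it is a subbundle with determinant $\sO(L)$. Being contracted by $\rho$ is invariant under deformation in $U_\rho$. So we may assume that $g$ avoids this subset and passes through a general point. Then $g^*\sN^\vee$ is a quotient of the nef bundle $g^*T_{U_\rho}$ and has degree at most $0$, so it is trivial. The map $\sO(2)\cong T_{\p^1}\to g^*\sN^\vee$ must vanish. Hence $\rho\circ g$ is constant.

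A very free curve of a general fibre is free in the total space. So if two fibrations satisfy (1), each contracts the general fibres of the other, and they define the same subfield of $\C(X)$.
\end{proof}

\begin{proof}[Proof of (4)]
Let $\Gamma$ be the normalised graph of $\rho$, with projections $\pi:\Gamma\to X$ and $\varphi:\Gamma\to Z$. Since $X$ is $\Q$-factorial, it is klt, and the exceptional locus of $\pi$ has pure codimension $1$ \cite[Cor. 2.63]{KM98}. We must show that no exceptional divisor dominates $Z$. We claim that any such divisor $E$ has negative coefficient in $\pi^*L$.

Near the generic point of $\pi(E)$, take the index one cover $X'$ of $L$. It is klt and \'etale in codimension $1$ over $X$. The pull-back of $L$ is $-\dv h$ for a rational function $h$, so $\eta=h\,\rho^*\omega$ is a reflexive $k$-form on $X'$. Let $Y$ be a resolution of the main component of $X'\times_X\Gamma$, with its map $\psi:Y\to Z$, and let $E'\subset Y$ be a prime divisor dominating $E$.

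Reflexive differential forms admit a functorial pull-back along all morphisms of klt varieties, compatible with the usual one \cite[Thm. 5.2]{Keb13}. Hence $h\,\psi^*\omega$ is regular on $Y$, and on a dense open subset of $E'$ its restriction is the pull-back of a form on the image of $E'$ in $X'$. At a general point of $E'$, the form $\psi^*\omega|_{E'}$ is regular and non-zero, with kernel $\ker d(\psi|_{E'})$. In particular $\ord_{E'}h\geqslant0$. The fibres of $E'\to X'$ have positive dimension, and $E'\to X'\times Z$ is generically finite onto its image. So some vector $v$ tangent to such a fibre has $d\psi(v)\ne0$. Contraction with $v$ kills $h\,\psi^*\omega|_{E'}$ but not $\psi^*\omega|_{E'}$. Thus $\ord_{E'}h>0$, which proves the claim.

If such an $E$ exists, then $-\pi^*L$ restricts to a non-zero effective divisor on the general fibre of $\varphi$. So $\pi^*L$ is negative on general complete intersection curves in these fibres, and these curves cover $\Gamma$. But $L$ is pseudo-effective by \eqref{inject} and \eqref{twisted}, a contradiction. Hence $\rho$ is almost holomorphic. If $Z$ is a curve, a positive-dimensional fibre of $\pi$ would dominate $Z$, so $\pi$ is an isomorphism.
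\end{proof}

\begin{rem}\label{sharp}
Every $\Q$-factorial projective klt pair $(Z,\sum(1-1/r_i)D_i)$ with pseudo-effective log canonical divisor occurs in Theorem \ref{main}. Indeed, $\kappa:X_M\to Z$ is good and satisfies \eqref{discrep}, so this subsection applies to it.

The theorem does not extend to log canonical varieties. If $X$ is the cone over a smooth plane cubic, then $X_{\reg}$ contains no rational curve. So (1) and (2) would make $\rho$ a birational contraction with $K_Z$ pseudo-effective, although $-K_X$ is ample. We do not know whether Theorem \ref{criterion} extends to log canonical varieties.
\end{rem}

\section{Proof of Theorem \ref{forms}}

Choose a dense open set $V\subset Z_{\reg}$ with \'etale coordinates $z_1,\dots,z_k$, over which $U_\rho\to Z$ is smooth with irreducible rationally connected fibres. Over $V$, the bundle $(\Omega^1_{U_\rho})^{\otimes m}$ has a filtration whose smallest term is $(\rho^*\Omega^1_V)^{\otimes m}$. On a fibre, each other graded piece is a direct sum of positive tensor powers of the cotangent bundle of that fibre. These have no non-zero sections, since very free curves cover a dense subset of the fibre. So a pluri-form on $X$ can be written $\sum h_I\,\rho^*dz_I$ over $V$, with regular functions $h_I$. The $h_I$ are constant on complete rational curves, hence on the fibres. Thus every pluri-form equals $\rho^*\theta$ for a unique rational tensor $\theta$ on $Z$.

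Conversely, let $\theta$ be a rational tensor of degree $m$ on $Z$. By reflexivity, $\rho^*\theta$ is a pluri-form if and only if it has no pole along any prime divisor $F\subset X$. Divisors dominating $Z$ impose no condition. Near a general point of a divisor $P$, write $\theta=\sum h_I\,dz_I$ in coordinates with $P=\{z_1=0\}$. By \eqref{order}, a divisor $F$ over $P$ imposes
\[
\ord_P(h_I)\geqslant-j_1(I)\Bigl(1-\frac1{r_F}\Bigr)\quad\text{for all }I .
\]
This is strongest when $r_F=r(P)$. It then says that $\theta$ belongs to $\sT^m(Z^\circ,\Delta^\circ)$ at the generic point of $P$. The divisors $P$ which occur are exactly the prime divisors of $Z^\circ$. Since $\sT^m(Z^\circ,\Delta^\circ)$ is locally free, the isomorphism follows. If $Z$ is a curve, then $Z^\circ=Z$ by admissibility, and $\sT^m(Z,\Delta_Z)=\sO_Z(mK_Z+\lfloor m\Delta_Z\rfloor)$. \qed

\section{Proof of Theorems \ref{criterion} and \ref{campana}}

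\begin{proof}[Proof of Theorem \ref{criterion}]
Assume (a), and let $g$ be a very free curve in $X_{\reg}$. For any line bundle $A$ and any $m>\deg g^*A$, the bundle $(\Omega^1_{X_{\reg}})^{\otimes m}\otimes A$ has no non-zero section on a general deformation of $g$. These deformations cover a dense subset of $X$, which gives (c) and (d). If $\dim Z>0$, embed $\sO_X(\rho^*H)$ in an ample line bundle. Then \eqref{inject} and \eqref{twisted} contradict (c). So (c) implies (b). Finally, (b) implies (a) because $\rho$ is good.

Now assume (d), and suppose that $\dim Z>0$. By Theorem \ref{main}, the klt pair $(Z,\Delta_Z)$ has a pseudo-effective log canonical divisor, no positive multiple of which has a non-zero section. This is impossible in each of the following cases:
\begin{itemize}
\item (NV) holds, since it implies non-vanishing for all projective lc pairs \cite[Thm. 1.4]{Has18};
\item $\dim Z\leqslant3$, by the log MMP and log abundance \cite{KMM94};
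\item $\dim Z=4$ and $Z$ is uniruled, by \cite{LM21}.
\end{itemize}
If $X$ is rationally connected, so is $Z$. If moreover $X$ is canonical, then $K_X$ is not pseudo-effective. In that case $\dim Z<\dim X$, for otherwise $L$ would be a canonical divisor of $X$, contradicting \eqref{inject} and \eqref{twisted}. This covers all the cases in the statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{campana}]
Apply Construction \ref{const} to $(Y,D)$, and Theorem \ref{main} to $X=X_M$. The general fibres of $\kappa:X\to Y$ are free curves in $U_\rho$. Hence $\rho=\chi\circ\kappa$ for a dominant rational map $\chi:Y\dashrightarrow Z$.

Suppose that $k=\dim Z>0$. Take $H$ as in \eqref{twisted} and an ample divisor $A\geqslant\chi^*H$ on $Y$. Since $\kappa$ is equidimensional, $\rho^*H\leqslant\kappa^*A$. By \eqref{inject}, for infinitely many $\ell$ there is a non-zero rational tensor $\theta=\chi^*(h\,\omega^{\otimes\ell})$ on $Y$ such that the poles of $\kappa^*\theta$ are bounded by $\kappa^*A$. By Lemma \ref{seifert} and \eqref{order}, applied to $\kappa$, this means that $\theta$ is a section of $\sT^{k\ell}(Y,D)\otimes\sO_Y(A)$. That contradicts slope rational connectedness.

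Hence $Z$ is a point and $X_{\reg}$ is rationally connected. Take a rational curve in $X_{\reg}$ through two general points, and let $g$ be its composition with $\kappa$. Since $\frac1{r_i}\kappa^*D_i$ is Cartier on $X_{\reg}$, the divisor $g^*D_i$ is divisible by $r_i$.
\end{proof}

\end{document}
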